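\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb{R})}
\DeclareMathOperator{\Ann}{Ann}

\title[Orbit closures of large rank and rel zero]{Orbit closures of large rank and rel zero in strata with zeros of bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $\GL$-orbit closure of rel zero in a stratum of abelian differentials whose zeros have order at most $m$. We prove that it is a full locus of covers as soon as its rank is at least $154(m+1)^2$. The bound does not depend on the genus. This establishes Mirzakhani's conjecture in large rank for all such orbit closures, and in particular in strata of quadratic differentials with singularities of odd and bounded order.

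We deduce this from a criterion valid in every stratum: an orbit closure of rel zero is a full locus of covers if one of its surfaces has fourteen equivalence classes of cylinders with disjoint closures. The covering is constructed on the boundary of the moduli space of multi-scale differentials, without an induction on the rank or the genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of $\GL$-orbit closures is among the main intended applications of the moduli space of multi-scale differentials \cite{BCGGM}. In this paper we use that space to classify, in all genera at once, the orbit closures that have rel zero and whose rank is large compared with the orders of the zeros.

By Eskin--Mirzakhani--Mohammadi \cite{EM,EMM} and Filip \cite{F}, an orbit closure $\M$ is an algebraic variety, locally defined by real linear equations in period coordinates. Project its tangent space to absolute cohomology. The \emph{rank} of $\M$ is half the dimension of the image, and the \emph{rel} is the dimension of the kernel. The obvious examples are the \emph{full loci of covers}. They are obtained from a covering $X\to Y$ of a translation or half-translation surface by letting $Y$, with the branch values marked, range over a component of its stratum.

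Mirzakhani conjectured that every orbit closure of rank at least two is of this kind. There are counterexamples of rank two and rel zero \cite{MMW,EMMW}. In rank at least three the conjecture is open.

\begin{thm}[Main theorem]\label{thm:main}
Let $\M$ be an orbit closure of rel zero in a stratum of abelian differentials whose zeros have order at most $m$. If
\[
\operatorname{rank}\M\ \ge\ 154\,(m+1)^2,
\]
then $\M$ is a full locus of covers of a component of a stratum of quadratic differentials with singularities of odd order.
\end{thm}

Neither the genus nor the degree of the covering is restricted, and no assumption is made on the field of definition. For holonomy double covers of quadratic differentials with singularities of odd order, the anti-invariant relative cohomology equals the anti-invariant absolute cohomology. The hypothesis on rel is therefore automatic.

\begin{cor}
Consider an orbit closure in a stratum of quadratic differentials of any genus, whose singularities have odd order at most $k$. If its rank is at least $154(k+2)^2$, then the holonomy double covers of its surfaces form a full locus of covers.
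\end{cor}

The orders of the zeros enter the proof only once, to find many disjoint configurations of saddle connections. The remaining argument gives the following.

\begin{thm}\label{thm:criterion}
Let $\M$ be an orbit closure of rel zero in an arbitrary stratum. Suppose that a surface in $\M$ has fourteen $\M$-equivalence classes of cylinders with pairwise disjoint closures. Then the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

These results fall short of the full conjecture. We do not treat positive rel, nor strata such as $\mathcal H(2g-2)$ in which all cylinders touch a common zero. The constants have not been optimized.

\medskip
\paragraph{\bf Earlier classification results}
The conjecture was proved by Mirzakhani--Wright \cite{MW2} when the rank equals the genus $g$, and by Apisa--Wright \cite{AW3} when the rank is at least $g/2+1$. The latter is the closest earlier result. The conjecture also holds in hyperelliptic components, by Apisa \cite{A}, and in genus three, by Aulicino--Nguyen \cite{AN}. In Theorem~\ref{thm:main} the rank stays fixed while the genus is arbitrary.

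Several ideas that we use are due to others. Degenerating cylinders and studying prime boundary varieties goes back to \cite{MW1,CW,AW3}. The monodromy argument in Proposition~\ref{prop:monodromy} is that of Benirschke \cite{B} and Benirschke--Dozier--Grushevsky \cite{BDG}. Proposition~\ref{prop:speeds} is an analogue for cone points of the slope $\pm1$ theorem for marked points in \cite{AW1}. Gluing a covering from two degenerations is the idea of the Diamond Lemma of \cite{AW2}.

\medskip
\paragraph{\bf New notions and techniques}
The cylinder deformation theorem relates whole cylinders to each other. In a covering of large degree a cylinder runs through many sheets, so the difficulty is to compare the sheets one at a time.

\smallskip
\emph{Moving points.} Collapse a family of parallel saddle connections. The monodromy around the resulting boundary divisor gives a tangent vector supported on that family. On the boundary this vector moves the new cone points and fixes all the other zeros. Disjoint families give points that move independently.

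\smallskip
\emph{Gates.} A saddle connection between two moving points has a symplectic dual supported on parallel saddle connections. We call this support a gate. Suppose that another such saddle connection, with different endpoints, crosses one edge of a gate. By antisymmetry of the symplectic form, it then has a parallel copy through \emph{every} edge of the gate. Thus the edges of a gate behave like the sheets of a covering.

\medskip
\paragraph{\bf From the boundary to the covering}
We assemble gates into small rigid clusters that can be moved around the surface. Moving two clusters along vertical rays shows that a first return map of the horizontal flow respects the sheets. This produces a covering on the boundary. Two more clusters allow us to extend it to the interior and to show that the base is unconstrained.

\section{Notation and background}\label{sec:background}

In this section we fix notation and state the results that we use.

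\subsection{Classes and their duals}
Throughout, $\M$ is an orbit closure of rel zero, $\Sigma$ is the set of zeros of a surface $X\in\M$, and $T\subset H^1(X,\Sigma;\RR)$ is the real tangent space of a chosen branch of $\M$. A \emph{path} is either closed or joins two zeros. Its \emph{class} is the functional that it defines on $T$. We often use the same letter for a path and its class. A surface is \emph{generic} if two periods are real multiples of each other only when their classes are proportional. Generic surfaces are dense.

The space $T$ is symplectic \cite{AEM}. Hence sending $\xi\in T$ to the class of its Poincar\'e dual is an isomorphism $T\to T^*$. We write $u\mapsto u^\sharp$ for the inverse, and
\[
\langle u,u'\rangle=u^\sharp(u')
\]
for the resulting symplectic form on $T^*$. For a closed curve $\gamma$ in $X\setminus\Sigma$, let $\gamma^*\in H^1(X,\Sigma;\RR)$ denote intersection with $\gamma$.

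A cohomology class is \emph{supported} on a graph or subsurface $O$ if it vanishes on all paths disjoint from $O$. If $u^\sharp$ vanishes on all closed curves disjoint from $O$, then $u$ is the class of a cycle in $O$, by Lefschetz duality.

\subsection{Cylinders}
Two cylinders are \emph{equivalent} if their core curves have proportional classes. We use the following results of Smillie--Weiss \cite{SW} and Wright \cite{W}.
\begin{itemize}
\item[(C1)] Every horocycle orbit closure contains a horizontally periodic surface.
\item[(C2)] If $\C$ is an equivalence class of cylinders with heights $h_C$ and cores $\gamma_C$, then $\sigma_\C=\sum h_C\gamma_C^*$ is tangent to the orbit closure. In particular $\C$ can be sheared and stretched while the rest of the surface is kept fixed.
\item[(C3)] A surface with the maximal number of horizontal cylinders is horizontally periodic. The number of its horizontal equivalence classes is at least the rank. Every tangent vector that vanishes on its core curves vanishes on all its horizontal saddle connections.
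\end{itemize}
In $\M$, the vector $\sigma_\C$ is a nonzero multiple of $\gamma_C^\sharp$. It follows that an equivalence class gains no new members under a small perturbation.

\subsection{Boundary varieties}
Our degenerations shrink finitely many saddle connections along a straight path in period coordinates, without shrinking the core of any cylinder. Such a path converges in the moduli space of multi-scale differentials to a point with two levels and no horizontal nodes.

The top level is a possibly disconnected translation surface $S$. Its marked points are the zeros not involved in the degeneration, together with the \emph{nodes}. For a node $f$, let $2\pi\kappa_f$ be its cone angle and let $\gamma_f\subset X$ be a loop around it. Let $U\subset T^*$ be spanned by the classes of paths in the lower level. Mirzakhani--Wright \cite{MW1} and Chen--Wright \cite{CW} prove the following.
\begin{itemize}
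\item[(B1)] The surface $S$ lies in an irreducible invariant subvariety $\N$ with tangent space $T_\N=\Ann(U)\subset T$. Statements (C1)--(C3) hold for $\N$.
\item[(B2)] The variety $\N$ is a product of \emph{prime} varieties, that is, of varieties that are not products. In a prime variety, the absolute periods of any one component of the surface locally determine those of all the others, and the ratios of the areas of the components are constant.
\end{itemize}
We call $\N$ a \emph{boundary variety}. Two components of $S$ belong to the same prime factor if they contain paths whose classes are nonzero and proportional on $T_\N$.

By (B2) and \cite{AEM}, the image of $T_\N$ in absolute cohomology is symplectic. The radical of $T_\N$ therefore consists of its \emph{rel vectors}, those that vanish on closed curves of $S$. A rel vector is given by a \emph{speed} at each marked point, well defined up to a constant on each component. It equals $u^\sharp$ for a combination $u$ of the classes $\gamma_f$.

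Conversely, we can \emph{regenerate}. Take a compact path of deformations of $S$ in $\N$, and a compact path of deformations of the lower level by restrictions of vectors in $T\otimes\mathbb C$. If the lower level is small enough, the two are realized simultaneously by a path in $\M$. Indeed, choose a complement to $\Ann(U)$ in $T$. The resulting path of periods is realized in the stratum by the plumbing coordinates of \cite{BCGGM}. It stays in $\M$ because $\M$ is closed and locally linear. We identify tangent spaces along such paths by parallel transport.

\section{Monodromy and disjoint graphs}\label{sec:graphs}

The goal of this section is to reduce both theorems to a statement about fourteen disjoint graphs.

\subsection{Tangent vectors from monodromy}

\begin{prop}\label{prop:monodromy}
For a degeneration as above and every $\xi\in T$, we have
\begin{equation}\label{eq:monodromy}
\sum_f \frac{\xi(\gamma_f)}{\kappa_f}\,\gamma_f^*\ \in\ T .
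\end{equation}
\end{prop}

\begin{proof}
In an orbifold chart at the limit point the boundary is a smooth divisor. By \cite{BCGGM}, the monodromy around it is the product of the Dehn twists about the $\gamma_f$ with exponents $a/\kappa_f$, where $a=\operatorname{lcm}(\kappa_f)$.

Since $\M$ is algebraic, its closure is analytic. Take a local irreducible component that contains our path. Its tangent spaces at smooth interior points are the translates of $T$ under powers of the monodromy. It contains a holomorphic disc through the limit point that otherwise consists of such points. Hence a positive power of the monodromy preserves $T$, which gives \eqref{eq:monodromy}.
\end{proof}

\begin{cor}\label{cor:dual}
Suppose that the collapsing saddle connections form a graph $\Gamma$ and all have classes proportional to $u$. Write $r_fu$ for the class of $\gamma_f$. Then $u^\sharp$ is a nonzero multiple of $\sum_f(r_f/\kappa_f)\gamma_f^*$. In particular it is supported on $\Gamma$.
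\end{cor}

\begin{proof}
The sum lies in $T$, and its Poincar\'e dual has class $(\sum r_f^2/\kappa_f)\,u$. It remains to see that some $r_f$ is nonzero. The vector $u^\sharp$ lies in the radical of $T_\N=\Ann(u)$, so it is a rel vector. Thus $u$ is a combination of the classes $\gamma_f$.
\end{proof}

\subsection{Cross graphs}
Let $X$ be generic, and let $\C_1,\dots,\C_r$, with $r\geq2$, be distinct equivalence classes of cylinders with disjoint interiors. Let $c_j$ be the class of a core of $\C_j$. An \emph{outer edge} of $\C_j$ is a saddle connection in the frontier of the closure $\overline\C_j$. Its class is a nonzero multiple of $c_j$.

Choose a saddle connection that crosses a cylinder of $\C_j$ and is contained in it. Let $v_j$ be its class. The \emph{cross graph} $\Gamma_j$ is the union of all saddle connections parallel to it. Evaluating the vectors $\sigma_{\C_i}$ shows that $\langle c_i,v_j\rangle\neq0$ exactly when $i=j$. In particular the $v_j$ are linearly independent.

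\begin{lm}\label{lm:cross}
The graph $\Gamma_j$ lies in $\overline\C_j$, and no component of $X\setminus\Gamma_j$ does.
\end{lm}

\begin{proof}
On a straight path transverse to $\C_j$, the vector $\sigma_{\C_j}$ measures the height traveled inside $\C_j$. So if such a path lies in $\overline\C_j$, then so does every straight path with a proportional class. This proves the first claim.

Suppose that a component $W$ of $X\setminus\Gamma_j$ lies in $\overline\C_j$. Apply (C1) to the horocycle flow that fixes the direction of $\Gamma_j$. This gives a cylinder $D\subset W$ transverse to $\C_j$. Its core pairs nontrivially with $c_j$. By (C2), some cylinder equivalent to $D$ therefore crosses an outer edge of $\C_j$. But all cylinders equivalent to $D$ lie in $\overline\C_j$, a contradiction.
\end{proof}

Consequently every leaf parallel to $\Gamma_j$, other than its edges, leaves $\overline\C_j$ in bounded time. Shrinking $\C_j$ in this direction thus collapses exactly $\Gamma_j$, and $v_j^\sharp$ is supported on $\Gamma_j$ by Corollary~\ref{cor:dual}. Several classes can be shrunk at the same time.

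\begin{prop}\label{prop:degree}
If all zeros have order at most $m$, then each $\Gamma_i$ meets at most $(4m+6)(2m+2)$ of the other cross graphs.
\end{prop}

\begin{proof}
Different cross graphs meet only at zeros. Shear each $\C_j$ to make $\Gamma_j$ vertical. Then at most $2m+2$ ends of edges of cross graphs lie at any one zero. Fix an outer edge $s$ of $\C_i$. Let $V$ consist of the endpoints of $s$ and their neighbors in $\Gamma_i$, so that $|V|\le 4m+6$. It suffices to show that every $\Gamma_j$ that meets $\Gamma_i$ also meets $V$.

Suppose that $\Gamma_j$ meets $\Gamma_i$ but not $V$. Make both graphs small, with $\Gamma_j$ much smaller than $\Gamma_i$, and rotate the period of $v_j$ by successive half-turns. During a half-turn, an end of an edge of $\Gamma_i$ slides along any straight chain of edges of $\Gamma_j$ that turns onto it. Since the graphs meet, this happens eventually. Stop after the first half-turn in which it does.

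The small saddle connections again form a vertical graph. Each edge that has just slid has length $\ell|v_i|-L|v_j|$ with $\ell,L>0$, where $|v|$ is the length of the period of $v$. The other edges of $\Gamma_i$ are unchanged. Now increase $|v_j|$ until some of the slid edges collapse. Their classes are proportional to a single class $u=v_i+cv_j$.

By Corollary~\ref{cor:dual}, the vector $u^\sharp$ is supported on slid edges. These are disjoint from $s$ by the choice of $V$, and so is $\Gamma_j$. Hence $u^\sharp(s)=v_j^\sharp(s)=0$. This contradicts $\langle v_i,c_i\rangle\ne0$.
\end{proof}

\begin{thm}\label{thm:graphs}
If a generic surface in $\M$ has fourteen pairwise disjoint cross graphs, then the conclusion of Theorem~\ref{thm:main} holds.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:criterion}, assuming Theorem~\ref{thm:graphs}]
Theorem~\ref{thm:criterion} follows by perturbing to a generic surface and applying Lemma~\ref{lm:cross}.

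For Theorem~\ref{thm:main}, perturb the surface given by (C3). This yields at least $154(m+1)^2$ classes with disjoint interiors. Since $(4m+6)(2m+2)+1\le 11(m+1)^2$, Proposition~\ref{prop:degree} lets us choose fourteen disjoint cross graphs one after the other.
\end{proof}

From now on $\Gamma_1,\dots,\Gamma_{14}$ are pairwise disjoint cross graphs, and the orders of the zeros are arbitrary.

\section{Moving points on the boundary}\label{sec:moving}

In this section we collapse the cross graphs and show that the resulting nodes move with speeds $0$ and $\pm1$.

For $J\subset\{1,\dots,14\}$, let $\N_J$ be the boundary variety obtained by collapsing the $\Gamma_j$ with $j\in J$. By Corollary~\ref{cor:dual}, a nonzero multiple of $v_j^\sharp$ has the form
\[
\nu_j=\sum_f x_f\,\gamma_f^*,\qquad \max_f|x_f|=1 ,
\]
where $f$ runs over the nodes that come from $\Gamma_j$. Since the graphs are disjoint, $\nu_j$ vanishes on every $v_i$. For $j\in J$ it is therefore a rel vector of $\N_J$. With suitable orientations its speed is $x_f$ at these nodes, and zero at all other marked points.

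Let $Z_j$ be the set of nodes with $x_f\neq0$. For $f\in Z_j$, the class of $\gamma_f$ is a nonzero multiple of $v_j$. A path in $S$ between marked points lifts to a regenerated surface. The class of the lift is well defined up to the $v_j$ that belong to its endpoints. We use a pairing involving such a path only when it does not depend on the lift.

\subsection{Weights}

\begin{lm}\label{lm:weights}
Let $S\in\N_J$ be generic, and let $e$ be a saddle connection with $\nu_k(e)\ne0$ for some $k\in J$.
\begin{itemize}
\item[(a)] If a closed curve $\gamma$ avoids the marked points and all saddle connections parallel to $e$, then $\langle e,\gamma\rangle=0$.
\item[(b)] Suppose that $e$ joins $Z_i$ to $Z_k$, with $i\neq k$. Then there are weights $n(e')$ on the saddle connections $e'$ parallel to $e$ such that
\begin{equation}\label{eq:weights}
\langle e,\gamma\rangle=\sum_{e'} n(e')\,(e'\cdot\gamma)
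\end{equation}
for every path $\gamma$ in the regenerated surface disjoint from $\Gamma_i\cup\Gamma_k$. If $n(e')\ne0$, then $e'$ is proportional to $e$ in $T^*$ modulo $v_i$ and $v_k$.
\end{itemize}
\end{lm}

\begin{proof}
For (a) put $i=k$. Rotate and regenerate so that $\Gamma_i$, $\Gamma_k$ and a lift of $e$ are horizontal, and the imaginary parts of the periods are otherwise generic. Every horizontal saddle connection then has a class $\alpha e+\beta v_i+\beta'v_k$, where we omit $\beta'$ if $i=k$.

We claim that the lengths of these saddle connections stay bounded as the lower level shrinks. None of them crosses $\Gamma_k$, so $\nu_k$ is bounded on them, and hence so is $\alpha$. A fixed vector in $T$ takes a value $O(1+\ell)$ on a saddle connection of length $\ell$. Thus $\beta$ and $\beta'$ are $O(1+\ell)$, while $\ell=O(1)+o(|\beta|+|\beta'|)$. This proves the claim. So apart from the edges of $\Gamma_i\cup\Gamma_k$, the horizontal saddle connections are close to chains of saddle connections of $S$ parallel to $e$.

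Now add real multiples of $\nu_k$ to the periods, with the sign that shortens $e$. This preserves the horizontal foliation. It slides each face of $\Gamma_k$ along the horizontal rays issuing from it. As for real rel \cite{MiW}, it is defined until a horizontal saddle connection has length zero, and it does not change the circumference of any horizontal cylinder.

The periods of $v_i$ and $v_k$ are generic, so the saddle connections that collapse first have classes proportional to a single class $u$. We have $\nu_k(u)\ne0$, so $e$ is a combination of $u$, $v_i$ and $v_k$. By Corollary~\ref{cor:dual}, the vector $e^\sharp$ is supported on these saddle connections and on $\Gamma_i\cup\Gamma_k$. This proves (a).

In (b), both $\nu_i$ and $\nu_k$ are nonzero on every saddle connection parallel to $e$, so each of them joins $Z_i$ to $Z_k$. When they are oriented in the same direction, the sign of the speed of a node determines whether they arrive there or leave. Hence each of the chains above has a single member, and (b) follows.
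\end{proof}

We call the set of $e'$ with $n(e')\neq0$ the \emph{support} of $e$. Applying (a) to small loops $\gamma_f$ gives the following.

\begin{cor}\label{cor:flux}
In the situation of Lemma~\ref{lm:weights}(b), every node in $Z_i\cup Z_k$ is an endpoint of a saddle connection parallel to $e$.
\end{cor}

\subsection{Insertion}\label{sec:insertion}
Let $\nu$ be a rel vector, and suppose that $S$ has no vertical saddle connection. The vertical rel flow for time $s$ cuts $S$ along the vertical rays of length $|x|s$ from each point of speed $x$, and reglues. The rays go upward if $x>0$ and downward if $x<0$. The tips of the rays become the marked point, and the complement of the rays is unchanged.

Let $I$ be a non-vertical segment without marked points in its interior. Suppose that its component contains a moving point, and that no ray passes through an endpoint of $I$. The rays are dense, so there is a first time at which they meet $I$. Slightly earlier, a tip nearest to $I$ spans with $I$ a triangle whose interior contains no marked point and meets no ray. We refer to this as \emph{inserting} a moving point at $I$.

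\begin{lm}\label{lm:everywhere}
The variety $\N_J$ is prime. For each $j\in J$, the speeds of $\nu_j$ are nonconstant on every component of $S\in\N_J$.
\end{lm}

\begin{proof}
By Lemma~\ref{lm:cross}, every component adjacent to $\Gamma_j$ contains an outer edge of $\C_j$. The class $c_j$ is nonzero on $T_{\N_J}$, because $\nu_j(c_j)\ne0$. So these components lie in one prime factor. Since $X$ is connected, $\N_J$ is prime.

Let $W$ be any component, and let $W'$ be one on which the speeds are nonconstant. Take a closed curve $\gamma\subset W$ with nonzero period. The vector $\gamma^\sharp$ vanishes on $U$, so it lies in $T_{\N_J}$. It is not a rel vector, since $\gamma\notin U$. By (B2) it is nonzero on some saddle connection $e$ of $W'$.

We may assume that $\nu_j(e)\ne0$. Otherwise, normalize the speeds on $W'$ to vanish at the ends of $e$ and insert a moving point at $e$. This writes $e$ as a difference of two saddle connections on which $\nu_j$ is nonzero, and we take one of them. Now perturb to a generic surface. By Lemma~\ref{lm:weights}(a), the curve $\gamma$ meets a saddle connection parallel to $e$. This saddle connection lies in $W$, and $\nu_j$ is nonzero on it.
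\end{proof}

\begin{prop}\label{prop:speeds}
Every node in $Z_j$ has speed $\pm1$.
\end{prop}

\begin{proof}
Let $i\neq k$ belong to $J$, and suppose that a saddle connection joins $f\in Z_i$ to $g\in Z_k$. On a generic surface, the ratio $|x_f|/|x_g|$ is the same for all parallel saddle connections. By Corollary~\ref{cor:flux} it equals the ratio of the two maximal speeds. Hence $|x_f|=|x_g|$.

Take a surface without horizontal or vertical saddle connections, and draw the rays of $Z_i$ for time one. Let $I$ be a horizontal first return segment to these rays, joining a ray of $f$ to a ray of $f'$. Insert a point $g\in Z_k$ at $I$. If we flow $Z_i$ until an endpoint of $I$ is a tip, we obtain a saddle connection from $g$ to $f$, or from $g$ to $f'$. Thus $|x_f|=|x_g|=|x_{f'}|$.

The horizontal flow is minimal on each component. Therefore all nonzero speeds on a component have the same absolute value. Applying this to $J=\{1,\dots,14\}$ defines a locally constant function on $X\setminus\bigcup\Gamma_j$. Applying it with $j$ omitted from $J$ shows that this function does not change across $\Gamma_j$. So it is constant, and equal to one.
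\end{proof}

\section{Clusters and gates}\label{sec:clusters}

We now let the moving points collide. The aim is to build four clusters, each with a gate that can be turned to face any direction at any of its nodes.

\subsection{Contractions}
A \emph{contraction} is a boundary variety $\N$ together with a partition of $J$ into \emph{clusters}. Each cluster $A$ has a set of nodes $Z_A$ and a rel vector $\nu_A=\sum_{j\in A}\nu_j$, with speed $\pm1$ on $Z_A$ and zero elsewhere. Contractions are defined inductively, starting from $\N_J$ with the partition into single elements.

Suppose that a saddle connection $e$ joins $Z_A$ to $Z_B$ on a generic surface. All parallel saddle connections join $Z_A$ to $Z_B$ and have the same length. After changing the signs of the $\nu_j$ with $j\in B$ if necessary, they join nodes of equal sign. The flow of $\nu_A$ in the direction of $e$ collapses them simultaneously. The limit lies in a new contraction, in which $A\cup B$ is a cluster. We call $e$ a \emph{prime collision} if this contraction is prime.

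Reversing the collisions \emph{opens} a cluster $A$. This replaces small discs around the nodes in $Z_A$ by a branched covering $p\colon D_A\to\Delta$ of a disc in the plane. The points of $Z_j$ lie over a point $p_j\in\Delta$, and $D_A$ has no other marked or ramification points. On each component of $D_A$ all nodes have the same sign, and $dp=\pm\omega$ with that sign. Moving $p_j$ is the deformation $\nu_j$. In particular we may rotate all the $p_j$ about the center of $\Delta$ by any real angle.

The space $U$ of a contraction is spanned by the $v_j$ and by one saddle connection for each collision. By Lemma~\ref{lm:weights}(b), every vector in $U^\sharp$ is supported on the union of the $\Gamma_j$ and the $D_A$. The collisions form a forest on $J$, so pairing with the $v_j$ shows that
\begin{equation}\label{eq:radical}
(U\cap U^\perp)^\sharp=\operatorname{span}\{\nu_A\}.
\end{equation}

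In the rest of this section $J=\{1,\dots,14\}$, and $\{13\}$ and $\{14\}$ remain clusters.

\begin{lm}\label{lm:residues}
In a prime contraction, every component contains nodes of both signs from every cluster. For $f\in Z_A$, the vector $\gamma_f^\sharp$ is a nonzero multiple of $\nu_A$.
\end{lm}

\begin{proof}
Lemma~\ref{lm:weights}(a) holds for a saddle connection $e$ with $\nu_A(e)\neq0$. Indeed, after the clusters are opened slightly, $e$ deforms to a saddle connection on which some $\nu_k$ is nonzero. The saddle connections parallel to that one have bounded length, so they are close to chains parallel to $e$. The proof of Lemma~\ref{lm:everywhere} now shows that every component meets every $Z_A$.

The loops $\gamma_f$ in a component add up to zero. Taking the coefficient of $v_{13}$ shows that $Z_{13}$ has both signs in each component.

The vector \eqref{eq:monodromy} is a rel vector, so by \eqref{eq:radical} it is a combination of the $\nu_B$. Take $\xi$ with $\xi(v_{13})=0$, and compare the speeds at $Z_A$ with those at nodes of $Z_{13}$ of both signs. We find that the class $\gamma_f/(x_f\kappa_f)$ does not depend on $f\in Z_A$. It is nonzero, because the sum of the $\gamma_f$ over the positive nodes of $Z_A$ is a nontrivial combination of the $v_j$ with $j\in A$. It lies in $U\cap U^\perp$, so its dual is a multiple of $\nu_A$. Summing the loops in a component once more shows that $Z_A$ has both signs there.
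\end{proof}

\begin{lm}\label{lm:primecollision}
Any two clusters $A,B$ of a prime contraction $\N$ have a prime collision.
\end{lm}

\begin{proof}
By Lemma~\ref{lm:residues} and insertion, they have some collision. In its contraction, choose a surface as in (C3). Then $\nu_{A\cup B}$ vanishes on all horizontal saddle connections. Undo the collision by separating $A$ from $B$ vertically by a small distance $\epsilon$. The horizontal leaves between the two heights are closed. Among the cylinders that they form, some have only nodes of $Z_A$ on one boundary and only nodes of $Z_B$ on the other. Call these \emph{thin}, and let $\C$ be the $\N$-equivalence class of one of them.

Perturb to a generic surface, by much less than $\epsilon$. Let $C$ be a thin cylinder in $\C$ of least height, with core $c$. Let $e$ be a shortest saddle connection across $C$. Every saddle connection $e'$ parallel to $e$ joins $Z_A$ to $Z_B$ and has the same length. So it crosses exactly one of the former horizontal cylinders, and this cylinder $C'$ is thin. Since $\sigma_\C(e')\ne0$, we have $C'\in\C$. By the choice of $C$, the saddle connection $e'$ is contained in $C'$.

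Each side of each $e'$ is therefore adjacent to a boundary edge of $C'$. This edge is not crossed by any saddle connection parallel to $e$, and its class is proportional to $c$. After $e$ is collapsed, all components adjacent to the collapsed saddle connections thus lie in one prime factor. Any other component lies in that factor too, by (B2) for $\N$.
\end{proof}

\subsection{Gates}
Open a cluster $A$, and let $b\subset D_A$ be a saddle connection from $Z_i$ to $Z_k$. We call its support a \emph{gate}. The edges of the gate are lifts of the segment $[p_i,p_k]$. Oriented in the same direction, they are congruent to $b$ modulo $v_i$ and $v_k$. This congruence and formula \eqref{eq:weights} persist along every deformation in which no $p_j$ crosses the segment.

Suppose that $[p_i,p_k]$ is a side of the convex hull of the $p_j$. Draw an outward normal ray from its midpoint, and lift this ray from each edge of the gate. The lifts leave $D_A$ in a set $P$ of directions at the nodes of $Z_A$. Rotating the $p_j$ by an angle $\theta$ rotates $P$ by $\theta$.

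\begin{lm}\label{lm:passing}
Suppose that the contraction is prime. Then $P$ contains a direction at every node of $Z_A$. Moreover, let $t$ be a prime collision from $A$ to a cluster $\{l\}$, with $l\ne13$. Then for some rotation of $P$, every direction in it starts a saddle connection parallel to $t$.
\end{lm}

\begin{proof}
Such a $t$ exists by Lemma~\ref{lm:primecollision}. Let $t_1,\dots,t_n$ be the saddle connections parallel to it. By Lemma~\ref{lm:residues}, every component of their complement contains a positive node of $Z_{13}$. So there is a path $\gamma_\alpha$ between two such nodes that crosses $t_\alpha$ once and crosses no other $t_\beta$. It pairs trivially with $U$. Hence $n_\alpha=\langle t,\gamma_\alpha\rangle$ does not depend on how $t$ is lifted.

Open $A$. Write $t_\alpha^j$ for the deformation of $t_\alpha$ to a saddle connection from $Z_j$, when it exists. If $t_\alpha^j$ exists for one $\alpha$, apply \eqref{eq:weights} to it and to the paths $\gamma_\beta$. We see that $t_\beta^j$ exists whenever $n_\beta\ne0$, and that the weights are the numbers $\pm n_\beta$. Next apply \eqref{eq:weights} to $\gamma_f$ for $f\in Z_A$. By Lemma~\ref{lm:residues}, every such $f$ is an endpoint of some $t_\alpha$ with $n_\alpha\ne0$.

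We may therefore rotate $A$ so that one of these $t_\alpha$ starts in $P$. Then $t_\alpha^i$ and $t_\alpha^k$ form a triangle with an edge $b$ of the gate. Hence $t_\beta^i$ and $t_\beta^k$ exist for every $\beta$ with $n_\beta\neq0$, and they form a triangle with a lift $b_\beta$ of $[p_i,p_k]$.

Let $b'$ be any saddle connection over $[p_i,p_k]$. Take a path between positive nodes of $Z_{13}$ that crosses $b'$ once and crosses no other lift of the segment. We can arrange that it meets no $t_\beta^k$, and that it meets $t_\beta^i$ only if $t_\beta^i$ starts in the sheet of $b'$. Pair this path with the relation $b=t_\alpha^i-t_\alpha^k$, using \eqref{eq:weights} for all three terms. It follows that $b'$ has nonzero weight exactly when $b'=b_\beta$ with $n_\beta\ne0$. So $P$ is the set of initial directions of these $t_\beta$, and both claims follow.
\end{proof}

\subsection{Tripods}\label{sec:tripods}
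Perform a prime collision of $\{1\}$ and $\{2\}$, and choose a gate between $Z_1$ and $Z_2$. Take a prime collision $t$ of $\{1,2\}$ and $\{3\}$. Rotate the pair as in Lemma~\ref{lm:passing}, and move $Z_3$ toward it along $t$.

The resulting cluster $A=\{1,2,3\}$ has an opening in which $p_3$ lies on the perpendicular bisector of $[p_1,p_2]$, and \emph{every edge of the gate is the base of a lifted triangle with apex in $Z_3$}. We call $A$ a \emph{tripod}. Let $P_A$ be the set of directions defined by the normal that points away from $p_3$. By Lemma~\ref{lm:passing} it meets every node of $Z_A$. The rotations of $P_A$ are the \emph{fibers} of $A$.

In the same way we build tripods $B=\{4,5,6\}$, $A'=\{7,8,9\}$ and $B'=\{10,11,12\}$. Regenerating $\Gamma_{13}$ and $\Gamma_{14}$ gives a contraction $\N_0$. Regenerating in addition $A'$, $B'$ and their six cross graphs gives a contraction $\N_1$, whose clusters are $A$ and $B$. Similarly we obtain $\N_2$, whose clusters are $A'$ and $B'$.

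By Lemma~\ref{lm:residues}, in each of these three varieties every component contains nodes of both signs from every cluster. Every component also contains a zero that is a vertex of $\Gamma_{13}$.

\section{The covering on the boundary}\label{sec:covering}

In this section we show that the fibers of a tripod are the fibers of a covering. Here $\N$ is one of $\N_0,\N_1,\N_2$. We denote two of its tripods by $A$ and $B$, and use the indices $1,\dots,6$ for them.

\begin{prop}\label{prop:test}
Let $S\in\N$ be generic. Let $e$ be a saddle connection that starts in a fiber $F$ of $A$ and ends in a fiber $F'$ of $B$. Then every direction in $F$ starts a saddle connection of the same length, and these saddle connections match $F$ bijectively with $F'$.

Moreover, orient them in the same direction. Then the dual of their sum agrees with an element of $T$ outside the collapsed locus.
\end{prop}

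\begin{proof}
Open both tripods slightly, rotated so that their gates face $F$ and $F'$. Then $e$ deforms to a saddle connection $w$ from $Z_3$ to $Z_6$. It crosses one edge $b$ of the gate of $A$ and one edge $b'$ of the gate of $B$. By \eqref{eq:weights} for the two gates,
\[
\langle b,w\rangle\ne0\qquad\text{and}\qquad\langle b',w\rangle\ne0 .
\]
A saddle connection parallel to $w$ is close to a saddle connection of $S$ parallel to $e$. It meets $D_A$ in a single lift of a ray from $p_3$. So it crosses at most one edge of the gate of $A$, and each edge is crossed by at most one of them. The same holds for $B$.

Every $w'$ in the support of $w$ is congruent to $w$ modulo $v_3$ and $v_6$. These two classes pair trivially with $b$ and $b'$. So $w'$ pairs nontrivially with $b$ and $b'$, and it crosses both gates.

Conversely, every edge $\beta$ of the gate of $A$ is congruent to $b$ modulo $v_1$ and $v_2$. These two classes pair trivially with $w$. So $\langle w,\beta\rangle=\langle w,b\rangle\neq0$. By \eqref{eq:weights} for $w$, the edge $\beta$ is crossed by a member of the support of $w$, whose weight does not depend on $\beta$. The same holds for $B$.

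Thus the support of $w$ matches the two gates bijectively, and all its weights are equal. Closing the tripods gives both claims.
\end{proof}

There is a saddle connection from $Z_A$ to $Z_B$, by insertion. Since fibers meet all nodes, there is then one from every node of $Z_A$. If two fibers of $A$ share a direction, rotate both so that this direction starts such a saddle connection. Both are then matched with the same fiber of $B$, so they are equal. Hence the fibers partition the directions at $Z_A$.

By continuity, the first claim of the proposition also holds on a non-generic surface, provided that the segments of length $|e|$ from $F$ have no marked points in their interiors.

\begin{prop}\label{prop:covering}
For generic $S\in\N$ there is a half-translation covering $q\colon S\to Y$, with $Y$ connected, whose fibers near each tripod are given by the fibers of that tripod.
\end{prop}

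\begin{proof}
Rotate $S$ so that no nonzero period is horizontal or vertical. Let $S(t,s)$ be obtained by the vertical flows of $\nu_A$ for time $t$ and of $\nu_B$ for time $s$. Let $R\subset S$ be the union of the rays of $A$ for time one. These rays are grouped into fibers.

Take a fiber of rays, the points $y_1,\dots,y_d$ at distance $t$ along them, and one side of the oriented rays. These data give a fiber of horizontal directions on $S(t,s)$. We may exclude countably many $t$, so that the horizontal trajectories from the $y_\alpha$ meet no marked point. Let $h$ be the smallest of their return times to $R$, and let $I_\alpha$ be the segment of length $h$ from $y_\alpha$. Suppose that $I_1$ ends on $R$, at distance $t'$ along a ray. We claim that the endpoints of all the $I_\alpha$ form a fiber on $R$.

Let $s$ be the first time at which the rays of $B$ meet $\bigcup I_\alpha$. Each $I_\alpha$ contains at most one of their tips. Indeed, two tips of the same sign would give a horizontal period, and two of opposite signs occur only for countably many $t$.

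Choose a tip whose distance from the start of its segment is smallest. It determines a saddle connection from $Z_A$ to $Z_B$ on $S(t,s)$. By Proposition~\ref{prop:test}, every $I_\alpha$ contains a tip at that distance, and these tips form a fiber of $B$. The remainder of $I_1$ is a saddle connection from $Z_B$ to $Z_A$ on $S(t',s)$. A second application of the proposition proves the claim.

So the first return map to $R$ sends fibers to fibers, and the return time is constant on each fiber. Declare $d$ points equivalent if they arise from a fiber on $R$ by flowing horizontally for the same time. This is an equivalence relation away from countably many leaves. Its closure in $S\times S$ is a finite union of graphs of isometries between rectangles.

The $d$ trajectories through a class of the closure can meet marked points at no more than one time, since $S$ has no horizontal period. A class of unmarked points can therefore be flowed to a fiber on $R$, in one of the two directions, without meeting a marked point. Hence near such a class the relation is given by maps $z\mapsto\pm z+c$. The quotient is thus a half-translation surface $Y$, and $q$ is a covering of degree $d$.

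The surface $Y$ is connected because a fiber of $A$ meets every component of $S$. The argument also showed that fibers of $B$ are fibers of $q$, and $B$ was an arbitrary second tripod.
\end{proof}

Mark on $Y$ its singularities and the images of the marked points of $S$. Let $\widehat Y$ be its holonomy double cover, possibly disconnected, with involution $\iota$. Let $\hat q\colon S\to\widehat Y$ be the lift of $q$ that is locally a translation. For a curve or arc $a$ in $\widehat Y$, put $a_S=\hat q^{-1}(a-\iota a)$. A cohomology class is \emph{pulled back} if it is the pullback of a $\iota$-anti-invariant class.

\begin{lm}\label{lm:curves}
Let $S\in\N_1$ be generic. Let $X\in\M$ be a regeneration, and let $O_1\subset X$ be a small neighborhood of the collapsed locus.
\begin{itemize}
\item[(i)] For every closed curve $c$ in $\widehat Y$ that avoids the marked points, $c_S^*$ agrees outside $O_1$ with an element of $T$.
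\item[(ii)] Every element of $T$ is pulled back on the complement of the fibers of $q$ that contain nodes.
\item[(iii)] If two zeros $z,z'$ are joined by a path outside $O_1$, then either $\hat q(z)=\hat q(z')$, or both of these points are fixed by $\iota$.
\end{itemize}
\end{lm}

\begin{proof}
Each saddle connection from $Z_A$ to $Z_B$ in the preceding proof transports back to an arc in $S$. This arc consists of a ray of $A$, a horizontal segment and a ray of $B$. If $a$ is its image in $\widehat Y$, then $a_S^*$ agrees outside $O_1$ with an element of $T$, by Proposition~\ref{prop:test}.

A closed curve can be pushed onto the rays of $A$ and their horizontal return segments without crossing a marked point. Each return segment, together with its two rays, is a difference of two arcs $a$. This proves (i).

Since $S$ is generic, all of $T_{\N_1}$ is pulled back. Let $U_1$ be the space $U$ of $\N_1$, so that $T/T_{\N_1}$ is dual to $U_1$. The vectors in $U_1^\sharp$ vanish outside $O_1$, and they give all functionals that vanish on $U_1\cap U_1^\perp$. The arcs $a$ connect nodes of $Z_A$ of both signs to nodes of $Z_B$. So the values of $(\nu_A,\nu_B)$ on them span $\RR^2$, and by \eqref{eq:radical} their duals give the remaining functionals. This proves (ii).

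Finally, suppose that $\hat q(z)$ is not fixed by $\iota$. Apply (i) to a small loop $c$ around it. The resulting vector in $T$ vanishes on closed curves outside $O_1$. So it lies in $U_1^\sharp$ and is supported on $O_1$. Thus $c_S^*$ vanishes on the path from $z$ to $z'$, which means that $\hat q(z')=\hat q(z)$.
\end{proof}

The same statements hold for $\N_2$, with a neighborhood $O_2$ and a space $U_2$.

\section{From the boundary to the interior}\label{sec:interior}

We now have all the tools to prove Theorem~\ref{thm:graphs}. We first glue the coverings over $\N_1$ and $\N_2$, and then determine the tangent space.

Choose $X\in\M$ close to $\N_0$, with period class $\omega_0+\epsilon\eta_1+\epsilon\eta_2$. Here $\omega_0$ vanishes on $U_1\oplus U_2$, while $\eta_1$ vanishes on $U_2$ and $\eta_2$ vanishes on $U_1$. Omitting $\eta_1$, $\eta_2$ or both gives surfaces $S_1\in\N_1$, $S_2\in\N_2$ and $S_0\in\N_0$. We may assume that all four surfaces are generic and that $\epsilon$ is small. Let $q_i\colon S_i\to Y_i$ be the coverings of Proposition~\ref{prop:covering}.

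\begin{prop}\label{prop:gluing}
There is a half-translation covering $q\colon X\to Y$ for which $O_1$ and $O_2$ are unions of fibers, and which is a deformation of $q_i$ outside $O_i$ for $i=1,2$. Every zero outside $O_1\cup O_2$ maps to a singularity of odd order.
\end{prop}

\begin{proof}
Remove from $Y_0$ discs of a fixed small radius about its marked points. Let $S^\circ$ be the preimage of what remains. Up to errors $O(\epsilon)$, it is also a subsurface of $S_1$, $S_2$ and $X$. We take $O_1$ and $O_2$ to be unions of components of $X\setminus S^\circ$.

The fibers of both $q_0$ and $q_1$ are obtained by moving a fiber of $A$ along parallel paths. On $S^\circ$ they therefore differ by $O(\epsilon)$. The same holds for $q_0$ and $q_2$, using $A'$.

The complement of $S^\circ$ in $S_1$ consists of the components of $O_2$ and of discs with at most one cone point. Each of these pieces covers a component of the complement of $q_1(S^\circ)$. Every component of $O_2$ contains a saddle connection. By Lemma~\ref{lm:curves}(iii), the part of $\widehat Y_1$ over its image contains a closed curve with nonzero period. A multiple of this curve, or of its image under $\iota$, lifts to every piece with the same image. So none of those pieces is a disc. Hence $O_2$ is a union of fibers of $q_1$, and its nodes form a union of fibers of $q_0$. By symmetry the same holds for $O_1$ and $q_2$.

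Consider a zero outside $O_1\cup O_2$. It is joined outside $O_1$ to a zero in $O_2$, which has a different image. By Lemma~\ref{lm:curves}(iii) it maps to a singularity of odd order. The image of a disc cannot contain two such singularities, again because closed curves in a disc have period zero. So outside $O_1\cup O_2$, both $q_1$ and $q_2$ are topologically the covering $q_0$, with the same marked branch values.

The surface $X\setminus O_1$ is obtained from the corresponding part of $S_1$ by adding $\epsilon\eta_1$ to the periods. This class is pulled back by Lemma~\ref{lm:curves}(ii), and it vanishes on $O_2$. So $q_1$ deforms to a covering defined on $X\setminus O_1$. Likewise $q_2$ deforms to a covering defined on $X\setminus O_2$.

On the overlap, the two bases are nearby flat structures with the same relative periods, so they are isometric. The two coverings are then nearby local isometries to the same surface, and they agree at the zeros. Every component of the overlap contains a zero, by Section~\ref{sec:tripods}. So the two coverings agree there, and they glue.
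\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $H\subset H^1(X,\Sigma;\RR)$ be the space of classes pulled back under $q$. It is the tangent space of the full locus of covers through $X$. It is spanned by the classes $c_X^*$, where $c$ is a closed curve in $\widehat Y$ that avoids the marked points. Since $X$ is generic, $T\subset H$. We prove the opposite inclusion.

First let $c$ lie over $q(O_2)$. By Lemma~\ref{lm:curves}(i), we have $c_X^*=\xi+\eta$ with $\xi\in T$ and $\eta$ supported on $O_1$. Then $\xi$ is supported on $O_1\cup O_2$, so $\xi=u_1^\sharp+u_2^\sharp$ with $u_i\in U_i$. The class
\[
c_X^*-u_2^\sharp\ =\ \eta+u_1^\sharp
\]
is supported on $O_2$ and also on $O_1$. Every component of $X\setminus(O_1\cup O_2)$ contains a zero. So every path is a sum of paths each of which avoids $O_1$ or $O_2$, and the displayed class vanishes. Thus $c_X^*\in T$. By symmetry the same holds for curves over $q(O_1)$.

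Next let $c$ avoid the preimage of $q(O_1)$. By Lemma~\ref{lm:curves}(i), the class $c_X^*$ differs from an element of $T$ by an element of $H$ supported on $O_1$. The latter is a combination of classes of curves over $q(O_1)$. So $c_X^*\in T$, and the same holds with $O_2$ in place of $O_1$.

Finally, the complement of $q(O_1\cup O_2)$ in $Y$ is connected, because $Y_0$ is connected. It contains a singularity of odd order, so its preimage in $\widehat Y$ is connected as well. Hence every closed curve in $\widehat Y$ is a sum of curves of the two kinds just treated, and $T=H$.

Therefore $\M$ is a full locus of covers of the stratum component that contains $Y$. A marked point of $Y$ of even order would give a nonzero rel vector in $H$. Since $\M$ has rel zero, all the orders are odd.
\end{proof}

\begin{thebibliography}{BCGGM}

\bibitem[A]{A} P.~Apisa, \emph{$\mathrm{GL}_2\RR$ orbit closures in hyperelliptic components of strata}, Duke Math. J. 167 (2018).

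\bibitem[AW1]{AW1} P.~Apisa and A.~Wright, \emph{Marked points on translation surfaces}, Geom. Topol. 25 (2021).

\bibitem[AW2]{AW2} P.~Apisa and A.~Wright, \emph{Reconstructing orbit closures from their boundaries}, Mem. Amer. Math. Soc. 298 (2024).

\bibitem[AW3]{AW3} P.~Apisa and A.~Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023).

\bibitem[AN]{AN} D.~Aulicino and D.-M.~Nguyen, \emph{Rank 2 affine manifolds in genus 3}, J. Differential Geom. 116 (2020).

\bibitem[AEM]{AEM} A.~Avila, A.~Eskin and M.~M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\RR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.

\bibitem[B]{B} F.~Benirschke, \emph{The boundary of linear subvarieties}, J. Eur. Math. Soc. 25 (2023).

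\bibitem[BDG]{BDG} F.~Benirschke, B.~Dozier and S.~Grushevsky, \emph{Equations of linear subvarieties of strata of differentials}, Geom. Topol. 26 (2022).

\bibitem[CW]{CW} D.~Chen and A.~Wright, \emph{The WYSIWYG compactification}, J. Lond. Math. Soc. 103 (2021).

\bibitem[EMMW]{EMMW} A.~Eskin, C.~McMullen, R.~Mukamel and A.~Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).

\bibitem[EM]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\RR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\RR)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[F]{F} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).

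\bibitem[MMW]{MMW} C.~McMullen, R.~Mukamel and A.~Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[MiW]{MiW} Y.~Minsky and B.~Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[MW1]{MW1} M.~Mirzakhani and A.~Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017).

\bibitem[MW2]{MW2} M.~Mirzakhani and A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. 167 (2018).

\bibitem[SW]{SW} J.~Smillie and B.~Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004).

\bibitem[W]{W} A.~Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
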